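\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ee}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Random walks on dense linear groups]{Random walks on dense linear groups:\\ a local limit theorem with exponent $5/4$}
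\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B15, 60B20, 60F05. Secondary 22E46, 43A85}
\keywords{Random walks on groups, local limit theorem, conditioned random walks, phase transition, free products}

\begin{abstract}
A random walk with a density on a simple Lie group of rank one returns to a compact set at time $n$ with probability of order $\varrho^n n^{-3/2}$, and the same order has been conjectured for every walk generating a dense subgroup. We construct a symmetric, finitely supported walk on a dense subgroup of $\mathrm{PSL}_2(\R)$, and more generally of $\mathrm{SO}_0(d,1)$, which satisfies a local limit theorem with exponent $5/4$. It occurs at the unique critical point of a segment of walks along which the exponent is otherwise $3/2$. For compactly supported walks we obtain the exponents $1+2^{-d}$. The proof combines a conditioned local limit theorem on the affine group with weighted operator bounds for a non-discrete free product acting on the sphere.
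\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Notation and background}
Fix $d\geq 2$. Let $G=\mathrm{SO}_0(d,1)$ be the identity component of the group preserving the form $x_1^2+\dots+x_d^2-x_{d+1}^2$, so that $G\simeq\mathrm{PSL}_2(\R)$ for $d=2$ and $G\simeq\mathrm{PSL}_2(\mathbb C)$ for $d=3$. With $K=\mathrm{SO}(d)$, the quotient $X=G/K$ is the hyperbolic space of dimension $d$. Its base point is denoted by $o$ and the identity of $G$ by $e$.

Let $\mu$ be a symmetric compactly supported probability measure on $G$, and let $g_1,g_2,\dots$ be independent with law $\mu$. We call $\mu$ \emph{non-degenerate} if its support generates a dense subgroup. The norm of convolution by $\mu$ on $L^2(G)$ is denoted by $\varrho(\mu)$. We say that $\mu$ has \emph{local limit exponent} $\kappa$ if there is a non-zero Radon measure $\vartheta$ on $X$ such that, for any continuous compactly supported function $F$ on $X$,
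\begin{equation}\label{LLT}
\lim_{n\to\infty} n^{\kappa}\varrho(\mu)^{-n}\,\E F(g_n\cdots g_1o)=\int_X F\,d\vartheta .
\end{equation}

When $\mu$ is non-degenerate and has a density, Bougerol's theorem \cite{Bou} gives $\kappa=3/2$. This is also the exponent in the local limit theorem for a centered real walk conditioned to stay positive, and the two facts are related through the affine group, see Le Page and Peign\'e \cite{LPP}. The conditioned theorem needs no density: Grama, Quint and Xiao \cite{GQX} proved it for the norm cocycle of any centered, proximal and strongly irreducible walk with an exponential moment. The exponent $3/2$ also governs finitely supported symmetric walks on free groups and on non-elementary hyperbolic groups \cite{Lal,Gou}.

It is therefore natural to expect that $\kappa=3/2$ for every non-degenerate $\mu$, and in particular for finitely supported ones. This conjecture is stated in \cite{Kog}; see also \cite{Bre,Sax}. The best result in its direction is due to Kogler \cite[Theorem 1.1]{Kog}: \emph{if $\mu$ is non-degenerate and the operator $\pi_0(\mu)$ defined in Subsection \ref{ss-harm} is quasicompact, then \eqref{LLT} holds with $\kappa=3/2$.} Here quasicompact means that the essential spectral radius is smaller than the spectral radius. Finitely supported measures with this property were constructed in \cite{Bg,BISG,BQ}.

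\subsection{Statement of main results}
Our main result shows that the exponent is not universal.

\begin{theorem}\label{main}
For any $d\geq2$, there exist a symmetric, finitely supported and non-degenerate probability measure $\mu$ on $G$, and a smooth positive function $\psi$ on $X$ with $\mu*\psi=\varrho(\mu)\psi$, such that, for any continuous compactly supported function $F$ on $X$,
\[
\lim_{n\to\infty} n^{5/4}\varrho(\mu)^{-n}\,\E F(g_n\cdots g_1o)=\int_X F(x)\psi(x)\,dx .
\]
\end{theorem}

The limit is a smooth eigenfunction, as the conjecture predicts, but the walk returns $n^{1/4}$ times more often than predicted. In particular, even the conjectured upper bound fails.

\begin{corollary}\label{cor}
Let $\mu$ be the measure constructed in Theorem \ref{main}. For any compact set $U\subset G$ with non-empty interior, there are constants $c,C>0$ such that, for all large $n$,
\[
c\,\varrho(\mu)^n n^{-5/4}\leq \Pb(g_n\cdots g_1\in U)\leq C\varrho(\mu)^n n^{-5/4}.
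\]
\end{corollary}

The new exponent marks a phase transition.

\begin{theorem}\label{phase}
For any $d\geq 2$, there exist symmetric finitely supported probability measures $\alpha,\nu$ on $G$ and a number $t_c\in(0,1)$ with the following properties. For any $t\in(0,1)$, the measure $\mu_t=(1-t)\alpha+t\nu$ is non-degenerate. It has local limit exponent $3/2$ if $t\neq t_c$, and it satisfies the conclusion of Theorem \ref{main} if $t=t_c$.
\end{theorem}

If one gives up the finite support, the transition can be repeated once in each dimension. This produces exponents arbitrarily close to $1$.

\begin{theorem}\label{tower}
For any $d\geq2$, there exists a symmetric, compactly supported and non-degenerate probability measure $\mu$ on $G$ such that, for any $R>0$,
\[
\lim_{n\to\infty} n^{1+2^{-d}}\varrho(\mu)^{-n}\,\Pb\big(\dist(o,g_n\cdots g_1o)\leq R\big)\in(0,\infty).
\]
\end{theorem}

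For $d\geq3$, the measure of Theorem \ref{tower} dominates a multiple of the Haar measure of $K$ and has an atom outside $K$. It is therefore spread out: one of its convolution powers is not singular. Bougerol's theorem is often quoted for all non-degenerate spread out measures, for instance in \cite{Kog}. In that generality it requires an additional assumption, such as quasicompactness.

Phase transitions for the exponent are known on discrete free products, by the work of Cartwright \cite{Car}, and Dussaule, Peign\'e and Tapie \cite{DPT} found new asymptotics at the transition point. In those examples the exponent is at least $3/2$, in agreement with a folklore conjecture on transitive graphs \cite[Conjecture 1.1]{Tan}. Corollary \ref{cor} shows that the analogous bound for compact subsets of Lie groups is false.

\subsection{Proof strategy and organization of the paper}
The measure $\alpha$ is carried by a group $H$ of affine maps fixing a boundary point $\xi$. The measure $\nu$ is close, in operator norm, to a $K$-bi-invariant measure $\omega$. The exponent can be guessed as follows. A trajectory which returns at time $n$ makes long excursions towards $\xi$. Each of them is a conditioned walk, so an excursion of length $k$ has weight $k^{-3/2}$. At $t=t_c$ these weights add up to one. An excursion then ends at time $n$ with probability of order $n^{-1/2}$, and about $\sqrt n$ excursions precede it. Their endpoints perform a walk on $X$, whose return costs a factor $(\sqrt n)^{-3/2}$. The product is $n^{-5/4}$.

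In the proof, the guess becomes a statement on rank one perturbations, since $\omega$ acts with rank one in the principal series. The main difficulty is the error $\nu-\omega$. It is small but not compact, and it moves the edge of the essential spectrum, exactly where precise asymptotics are needed. We locate the new edge by the subordination identity for free products, see \cite[Section 9]{Woe}. The resulting series cannot be summed by bounding the $L^2$ norms of its factors, and no ping-pong partition is available because the group is dense. We replace the partition by a weight on the sphere, defined as a supremum over all reduced words. It is similar in spirit to the escape functions of hyperbolic dynamics \cite{FS}. Its integrability comes from a counting argument of the kind used by Siegel for small divisors \cite{Sie}.

Section \ref{s-crit} treats critical rank one perturbations. Section \ref{s-aff} contains the conditioned estimates on the affine group. The weight is constructed in Section \ref{s-weight} and applied to the resolvent in Section \ref{s-res}. The main results are proved in Section \ref{s-proof}. Two lemmas needed to choose $\alpha$ and $\nu$ are proved in Appendix \ref{app}.

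\section{Critical rank one perturbations}\label{s-crit}

In this section we show that a critical perturbation halves the exponent of the singularity of the resolvent.

\subsection{Harmonic analysis}\label{ss-harm}
Identify the unit sphere $\Sp\subset\R^d$ with the set of isotropic lines by $x\mapsto\R v$, where $v=(x,1)$, and equip it with the uniform probability $dx$. Let $\sigma(g,x)=\log(\|gv\|/\|v\|)$ be the norm cocycle. For $r\in\R$, the formula
\[
\pi_r(g)f(x)=e^{-(\frac{d-1}2+ir)\sigma(g^{-1},x)}f(g^{-1}x)
\]
defines a unitary representation on $L^2(\Sp)$, and $\varrho(\mu)=\|\pi_0(\mu)\|$, see \cite[Section 2.1]{Kog}. Let $\Pi$ be the orthogonal projection onto the constants, and let $\varphi_r(g)=\ip{\pi_r(g)1}{1}$ be the spherical function, which is real and even in $r$. For a measure $\chi$ on $G$, put $\widehat\chi(r)=\int\varphi_r\,d\chi$. If $\chi$ is $K$-bi-invariant, then $\pi_r(\chi)=\widehat\chi(r)\Pi$.

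We recall the following facts from \cite[Chapter III]{Hel}. For $F\in C_c^\infty(X)$, set $\widehat F(r)=\int_GF(go)\pi_r(g)1\,dg$. The norm $\|\widehat F(r)\|_\infty$ decays faster than any power of $r$. We have $\|F\|_2^2=\int_0^\infty\|\widehat F(r)\|_2^2\,\fm(r)dr$, where $\fm$ is continuous and positive on $(0,\infty)$, $\fm(r)=O(r^{d-1})$ at infinity, and $\fm(r)/r^2$ has a finite positive limit at $0$. For symmetric $\mu$, the inversion formula gives
\begin{equation}\label{inv}
\int_G F(go)\,\mu^{*n}(dg)=\int_0^\infty\ip{\pi_r(\mu)^n\widehat F(r)}{1}\,\fm(r)dr .
\end{equation}

\begin{lemma}\label{shape}
Let $\chi$ be a positive measure on $G$ with $\chi(G\setminus K)>0$. Assume that the integral of $(1+|\sigma|)^2e^{-(d-1)\sigma/2}$ with respect to $\chi(dg)dx$ is finite, where $\sigma=\sigma(g^{-1},x)$. Then $\widehat\chi$ is of class $C^2$, and $\widehat\chi(0)-\widehat\chi(r)\geq c\min\{1,r^2\}$ for some $c>0$.
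\end{lemma}

\begin{proof}
The function $\widehat\chi$ is the cosine transform of a finite positive measure on $\R$ with a second moment. This measure has a non-zero absolutely continuous part, because $\sigma(g^{-1},\cdot)$ has an absolutely continuous law when $g\notin K$. Hence $\widehat\chi(0)-\widehat\chi(r)$ is positive for $r\ne0$ and has order $r^2$ near $0$. By the Riemann--Lebesgue lemma, it stays away from $0$ at infinity.
\end{proof}

\begin{lemma}\label{taub}
Let $(u_n)$ be a non-negative, non-increasing and summable sequence, let $\varrho>0$, and set $I(\ee)=\sum_{n}u_n\varrho^n(\varrho+\ee)^{-n-1}$. If $\ee^{-\beta}(I(0)-I(\ee))\to a\in[0,\infty)$ as $\ee\downarrow0$, for some $\beta\in(0,1)$, then $n^{1+\beta}u_n\to a\beta\varrho^{1+\beta}/\Gamma(1-\beta)$.
\end{lemma}

\begin{proof}
With $s=\varrho/(\varrho+\ee)$, we have $\varrho(I(0)-I(\ee))=(1-s)\sum_ks^k\sum_{n\geq k}u_n$. Apply Karamata's Tauberian theorem to the tails, and then the monotone density theorem \cite[Section 1.7]{BGT}.
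\end{proof}

\subsection{Halving of the exponent}
Let $\varrho>0$. Let $(T^0_r)$ be a norm continuous family of self-adjoint operators on $L^2(\Sp)$ with $T_r^0\leq\varrho$. Let $\theta\geq0$ be a bounded continuous function such that $T_r=T_r^0+\theta(r)\Pi$ is non-negative. For $\ee>0$, write
\[
Q(\ee,r;f,f')=\ip{(\varrho+\ee-T_r^0)^{-1}f}{f'},\qquad Q(\ee,r)=Q(\ee,r;1,1).
\]
The number $\varrho+\ee$ is an eigenvalue of $T_r$ if $\theta(r)Q(\ee,r)=1$. If $\theta(r)Q(\ee,r)<1$, it lies above the spectrum of $T_r$, and
\begin{equation}\label{krein}
\ip{(\varrho+\ee-T_r)^{-1}f}{f'}=Q(\ee,r;f,f')+\frac{\theta(r)\,Q(\ee,r;f,1)\,Q(\ee,r;1,f')}{1-\theta(r)Q(\ee,r)} .
\end{equation}
Let $\mathcal V$ be either $L^\infty(\Sp)$ or the space of constants. We call a continuous map $\mathbf f:r\mapsto f_r\in\mathcal V$ on $[0,\infty)$ \emph{admissible} if
\[
\|\mathbf f\|_*^2=\sup_{r\leq1}\|f_r\|_\infty^2+\int_0^\infty\|f_r\|_\infty^2\,\fm(r)dr<\infty .
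\]
We then put $I_{\mathbf f}(\ee)=\int_0^\infty\ip{(\varrho+\ee-T_r)^{-1}f_r}{f_r}\fm(r)dr$ and $I_{\mathbf f}(0)=\lim_{\ee\downarrow0}I_{\mathbf f}(\ee)$.

\begin{proposition}\label{crit}
Let $\beta\in(0,1)$ and assume the following.
\begin{itemize}
\item[(C1)] For $0<\ee\leq1$ and $f,f'\in\mathcal V$,
\[
Q(\ee,r;f,f')=Q(0,r;f,f')-\ee^\beta Q'(\ee,r;f,f'),
\]
where $Q(0,r;f,f')$ is continuous in $r$, and both it and $Q'$ are bounded by $C\|f\|_\infty\|f'\|_\infty$.
\item[(C2)] $Q'(\ee,r;1,1)$ has a positive limit as $(\ee,r)\to(0,0)$.
\item[(C3)] $B(r)=1-\theta(r)Q(0,r)$ is at least $c\min\{1,r^2\}$, and $B(r)/r^2$ has a finite limit at $0$.
\end{itemize}
Then $T_r\leq\varrho$. There are constants $C,c_1,c_2>0$ such that, for all admissible $\mathbf f,\mathbf f'$ and $0<\ee\leq1$,
\begin{gather}
I_{\mathbf f}(0)+\ee^{-\beta/2}\big(I_{\mathbf f}(0)-I_{\mathbf f}(\ee)\big)\leq C\|\mathbf f\|_*^2,\label{crit1}\\
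\lim_{\ee\downarrow0}\ee^{-\beta/2}\big(I_{\mathbf f}(0)-I_{\mathbf f}(\ee)\big)=c_1|Q(0,0;f_0,1)|^2,\label{crit2}\\
\lim_{n\to\infty}n^{1+\beta/2}\varrho^{-n}\int_0^\infty\ip{T_r^nf_r}{f_r'}\,\fm(r)dr=c_2\,Q(0,0;f_0,1)\,Q(0,0;1,f_0').\label{crit3}
\end{gather}
\end{proposition}

\begin{proof}
The denominator in \eqref{krein} is $B(r)+\ee^\beta k$, where $k=\theta(r)Q'(\ee,r;1,1)\in[0,C]$. Since $B(0)=0$, we have $\theta(0)>0$. As $Q(\ee,r)$ is strictly decreasing in $\ee$, the denominator is positive for all $r$ and all $\ee>0$. Thus $T_r\leq\varrho$.

By (C3), $\fm/B$ is bounded on $(0,1]$ and $1/B$ is bounded on $[1,\infty)$. Hence \eqref{krein} and (C1) give $I_{\mathbf f}(0)\leq C\|\mathbf f\|_*^2$ and
\[
I_{\mathbf f}(0)-I_{\mathbf f}(\ee)=\int_0^1\theta(r)|Q(0,r;f_r,1)|^2\,\frac{\fm(r)}{B(r)}\,\frac{k}{\ee^{-\beta}B(r)+k}\,dr+O\big(\ee^\beta\|\mathbf f\|_*^2\big).
\]
Substitute $r=\ee^{\beta/2}y$. The last fraction is at most $C/(1+y^2)$, and by (C2) and (C3) it tends to $1/(1+ay^2)$ for some $a>0$. This proves \eqref{crit1} and, by dominated convergence, \eqref{crit2}.

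Because $0\leq T_r\leq\varrho$, the sequence $u_n=\varrho^{-n}\int\ip{T_r^nf_r}{f_r}\fm(r)dr$ is non-increasing. Lemma \ref{taub} gives \eqref{crit3} for $\mathbf f=\mathbf f'$, and the general case follows by polarization.
\end{proof}

\section{Conditioned estimates on the affine group}\label{s-aff}

We now introduce the measure $\alpha$, whose resolvent has a singularity of exponent $\beta=1/2$.

\subsection{Formulation of the result}
The stereographic projection from $\xi_0=(0,\dots,0,1)$ identifies $\Sp\setminus\{\xi_0\}$ with $\R^{d-1}$. Let $\mathbf e$ be the first basis vector of $\R^{d-1}$. The maps $y\mapsto2y$ and $y\mapsto2y+\mathbf e$ are induced by two elements of $G(\Q)$. Let $a_0,a_1$ be their conjugates by an element $g_0\in G$, which will be chosen in Lemma \ref{generic}. They generate a group $H$ fixing $\xi=g_0\xi_0$, with word length $|\cdot|$. Set
\[
\alpha=\tfrac12\delta_e+\tfrac18\big(\delta_{a_0}+\delta_{a_1}+\delta_{a_0^{-1}}+\delta_{a_1^{-1}}\big),\qquad A_r=\pi_r(\alpha),
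\]
so that $0\leq A_r\leq 1$. The \emph{depth} of $x\in\Sp$ is $D(x)=\log(6/|x-\xi|)\geq1$. Since $H$ fixes $\xi$,
\begin{equation}\label{depth}
D(hx)\leq D(x)+C|h|,\qquad h\in H.
\end{equation}
Functions on $\Sp$ will be identified with multiplication operators. The derivatives of $A_r^n$ in $r$, up to order three, are dominated by the positivity preserving operator
\[
\bar A_nf(x)=\sum_{h\in H}\alpha^{*n}(h)\big(1+|\sigma(h^{-1},x)|\big)^3\pi_0(h)f(x).
\]
By the cocycle identity, $\bar A_n$ is self-adjoint and $\bar A_nf\leq\bar A_{n-m}\bar A_mf$ for $f\geq0$ and $m\leq n$.

\begin{proposition}\label{aff}
There are constants $c,C>0$ such that, for $n\geq1$,
\begin{equation}\label{aff1}
\|\alpha^{*n}\|_{\ell^2(H)}\leq Ce^{-cn^{1/3}},\qquad \|D^{-8}\bar A_nD^{-8}\|\leq Cn^{-3/2}.
\end{equation}
If $f,f'\in L^2(\Sp)$ vanish near $\xi$, then $n^{3/2}\ip{A_r^nf}{f'}$ converges for any $r\in\R$. Moreover, $\liminf n^{3/2}\ip{A_0^n1}{1}>0$.
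\end{proposition}

It follows that Lemma \ref{shape} applies to $\chi=\sum_{n\geq0}\alpha^{*n}$. Thus
\begin{equation}\label{Q0}
Q_0(r):=\sum_{n\geq0}\ip{A_r^n1}{1}\quad\text{satisfies}\quad Q_0(0)-Q_0(r)\geq c\min\{1,r^2\}.
\end{equation}

\subsection{Proof of Proposition \ref{aff}}
We decompose according to the minimum of the dilation, a classical method for such groups \cite{LPP,Tan}. Use the coordinate $y\in\R^{d-1}$ transported by $g_0$, for which $|D-\log(1+|y|)|\leq C$. The product $\gamma_n$ of $n$ independent elements with law $\alpha$ acts by
\begin{equation}\label{digits}
\gamma_ny=2^{S_n}y+B_n\mathbf e,\qquad B_n=\sum_{k=1}^n(S_k-S_{k-1})\,\epsilon_k\,2^{S_n-\max\{S_{k-1},S_k\}} .
\end{equation}
Here $S$ is the lazy simple random walk on $\mathbb Z$, and the $\epsilon_k$ are uniform in $\{0,1\}$, independent of each other and of $S$. For $i,j\geq0$, let $P_n(i,j)$ be the probability that $i+S$ stays non-negative up to time $n$ and ends at $j$. By reflection, $P_n(i,j)=\Pb(S_n=j-i)-\Pb(S_n=i+j+2)$. Since $\Pb(S_n=k)=4^{-n}\binom{2n}{n+k}$, we get the conditioned local limit theorem
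\begin{equation}\label{ballot}
n^{3/2}P_n(i,j)\leq C(i+1)(j+1),\qquad n^{3/2}P_n(i,j)\to\tfrac4{\sqrt\pi}(i+1)(j+1).
\end{equation}
The event $\mathcal E_n(i,j)=\{\min_{k\leq n}S_k=-i,\ S_n=j-i\}$ has probability $P_n(i,j)-P_n(i-1,j-1)$, where the last term is $0$ if $ij=0$.

\emph{The first bound.} Given $S$, select one crossing time for each edge of $\mathbb Z$ which is crossed. The corresponding $\epsilon_k$ multiply distinct powers of $2$ in \eqref{digits}. Hence $\Pb(\gamma_n=e\mid S)\leq2^{-R_n}$, where $R_n=\max_{k\leq n} S_k-\min_{k\leq n} S_k$. As $\Pb(R_n\leq n^{1/3})\leq Ce^{-cn^{1/3}}$ and $\|\alpha^{*n}\|_{\ell^2}^2=\alpha^{*2n}(e)$, the bound follows.

\emph{The second bound.} On $\mathcal E_n(i,j)$, the selected powers include $1,2,\dots,2^{j-1}$. Given $S$ and all the other $\epsilon_k$, the variable $B_n$ is therefore uniform on a translate of $\{1,\dots,2^j\}$. With $W_t=\{D\leq t\}$, we obtain for any $x$
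\[
\Pb(\gamma_nx\in W_t\mid S)\leq p_j:=\min\{1,Ce^t2^{-j}\},\qquad \Pb(\gamma_n^{-1}x\in W_t\mid S)\leq p_i ,
\]
the second inequality being the first one for the reversed walk. Let $f,f'\geq0$ be supported in $W_t$. Then $\ip{\pi_0(\gamma_n)f}{f'}\leq\|f\one_{\gamma_n^{-1}W_t}\|_2\|f'\one_{\gamma_nW_t}\|_2$. By the Cauchy--Schwarz inequality, the expectation of this product given $S$ is at most $\sqrt{p_ip_j}\,\|f\|_2\|f'\|_2$. The spherical derivative of $\gamma_n$ at $x$ is $e^{-\sigma(\gamma_n,x)}$, and it is comparable to $2^{S_n}(1+|y|^2)/(1+|\gamma_ny|^2)$. So $|\sigma(\gamma_n,x)|\leq C(t+i+j)$ when $x,\gamma_nx\in W_t$. By \eqref{ballot}, for $t\geq 1$,
\begin{equation}\label{dom}
n^{3/2}\|\one_{W_t}\bar A_n\one_{W_t}\|\leq C\sum_{i,j\geq0}(t+i+j)^3(i+1)(j+1)\sqrt{p_ip_j}\leq Ct^7 .
\end{equation}
Summing over the dyadic values of $D$ on both sides gives the second bound.

\emph{The limit.} By the domination \eqref{dom}, it suffices to show that, for fixed $i,j$, the law of $B_n$ given $\mathcal E_n(i,j)$ converges weakly to a probability measure. Fix $m$, and prescribe the first $m$ and the last $m$ steps. The probability of these steps together with $\mathcal E_n(i,j)$ is a fixed linear combination of at most two terms $P_{n-2m}(i',j')$. By \eqref{ballot}, the conditional law of these $2m$ steps converges, and so does the law of their contribution to $B_n$. The absolute value of the contribution of the other steps, integrated over $\mathcal E_n(i,j)$, is at most
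\[
\sum_{m<k\leq n-m}\ \sum_{l\geq0}2^{j-l}P_k(i,l)P_{n-k}(l,j)\leq C_{i,j}\,n^{-3/2}m^{-1/2}.
\]
Letting $m\to\infty$ proves the weak convergence. The event $\mathcal E_n(0,0)$ alone gives the last assertion. \qed

\section{Weighted bounds for the free product}\label{s-weight}

This section contains the main estimate of the paper.

\subsection{Formulation of the result}
We first choose $g_0$ and $\nu$ by means of two lemmas, which are proved in Appendix \ref{app}. For $\lambda\in G(\Q)$ with least common denominator $k$, put $\hgt(\lambda)=1+\log(k\|\lambda\|)$. This height is subadditive.

\begin{lemma}\label{generic}
There exist $g_0\in G$ and constants $C,\tau\geq1$ such that, for any $j\geq1$, any $\lambda_i\in G(\Q)\setminus\{e\}$ and any $h_i\in H\setminus\{e\}$,
\[
D(\lambda_jh_j\lambda_{j-1}\cdots h_2\lambda_1\xi)\leq C\Big(\sum|h_i|+\sum\hgt(\lambda_i)\Big)^\tau .
\]
\end{lemma}

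\begin{lemma}\label{approx}
There exist a compact set $\mathcal C\subset G$, a $K$-bi-invariant probability measure $\omega$ on $\mathcal C$ with $\widehat\omega\geq0$, and a constant $C$ with the following property. For any small $\eta>0$, there is a symmetric probability measure $\nu$, carried by matrices in $\mathcal C\cap G(\Q)$ with a common denominator at most $\eta^{-C}$, such that
\[
\pi_r(\nu)\geq0\quad\text{and}\quad\|\pi_r(\nu)-\pi_r(\omega)\|\leq\eta\quad\text{for all }r\in\R.
\]
If $d\geq3$, the support of $\nu$ generates a dense subgroup of $K$.
\end{lemma}

From now on $g_0$, $\alpha$ and $\omega$ are fixed, and $\eta$ is small. In this section and the next one, the constants do not depend on $\eta$ or on $r$. Set
\[
E_r=\pi_r(\nu)-\widehat\omega(r)\Pi,\qquad Y_n=A_r^n-\alpha^{*n}(e),\qquad Z_m=E_r^m-\nu^{*m}(e).
\]
Every term in the expansion of $E_r^m-\pi_r(\nu)^m$ contains a factor $\Pi$. As $\sigma$ is bounded on $\mathcal C\times\Sp$,
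\begin{equation}\label{kernel}
\partial_r^k\big(E_r^m-\pi_r(\nu)^m\big)\ \text{ has an integral kernel bounded by }C^m,\quad 0\leq k\leq3.
\end{equation}
Let $f$ be the $L^2$-normalized indicator of a ball shrinking to a point which is fixed by no non-trivial element of the support of $\nu^{*m}$. By \eqref{kernel}, $\ip{E_0^mf}{f}\to\nu^{*m}(e)$. Therefore
\begin{equation}\label{atom}
\nu^{*m}(e)\leq\eta^m .
\end{equation}

\begin{proposition}\label{weight}
For small $\eta$, there is a positive measurable function $\Omega$ on $\Sp$ with $\|\Omega\|_4+\|\Omega^{-1}\|_4\leq C$ such that, for $n,m\geq1$, $r\in\R$ and $0\leq k\leq3$,
\[
\|\Omega^{-1}(\partial_r^kY_n)\Omega^{-1}\|\leq Cn^{-3/2},\qquad \|\Omega(\partial_r^kZ_m)\Omega\|\leq(C\eta^{1/2})^m .
\]
\end{proposition}

These operators are first defined on functions on whose support $\Omega$ and $\Omega^{-1}$ are bounded, and are then extended to $L^2(\Sp)$.

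\subsection{Construction of the weight}
Let $\Lambda$ be the group generated by the support of $\nu$, with the corresponding word length $|\cdot|$. By Lemma \ref{generic}, $H\cap\Lambda=\{e\}$. Choose a positive integer $N=O(\log(1/\eta))$ such that the support of $\nu$ has at most $e^N$ elements, each of height at most $N$.

A \emph{letter} is a non-trivial element $h\in H$ or $\lambda\in\Lambda$. With $M=16\tau+8$, its size $l$ and its cost $\mathsf c$ are
\[
l(h)=|h|,\quad l(\lambda)=N|\lambda|,\qquad \mathsf c(h)=(1+|h|)^M,\quad \mathsf c(\lambda)=\eta^{-|\lambda|/4}.
\]
A \emph{word} $\gamma=(\gamma_1,\dots,\gamma_k)$ is a sequence of letters taken alternately in the two groups. It acts as $\gamma_k\cdots\gamma_1$, and its size is $L(\gamma)=\sum l(\gamma_i)$. There are at most $e^{CL}$ words of size $L$, and they are $e^{CL}$-bi-Lipschitz on $\Sp$. The \emph{value} of $\gamma$ at $x$ is
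\[
\prod_{i:\,\gamma_i\in\Lambda}D(\gamma_i\cdots\gamma_1x)^8\Big/\prod_{i=1}^k\mathsf c(\gamma_i),
\]
and the empty word has value $1$. Let $U_H(x)$ be the supremum of the values at $x$ of the empty word and of the words with $\gamma_1\in H$. Define $U_\Lambda(x)$ in the same way, and put
\[
\Theta=U_\Lambda/U_H,\qquad \Omega=D^8/\Theta .
\]

\begin{lemma}\label{siegel}
For small $\eta$, the functions $U_H$ and $U_\Lambda$ have moments of all orders, bounded independently of $\eta$.
\end{lemma}

\begin{proof}
Let $D^*(x)=\sup_\gamma D(\gamma x)/L(\gamma)$, the supremum being over non-empty words. If $L(\gamma)=L$, the set $\{x:D(\gamma x)>tL\}$ has measure at most $Ce^{(C-t)L}$. Summing over $\gamma$, we see that $\{D^*>t\}$ has measure at most $Ce^{-t}$. It thus suffices to bound the value of any word at $x$ by $\max\{1,D^*(x)\}^8$.

We may assume that $D^*(x)<\infty$ and that the word contains letters $\lambda_1,\dots,\lambda_J$ of $\Lambda$, with $J\geq1$. Let $y_1,\dots,y_J$ be the points reached from $x$ just after these letters. For $i\geq2$, we have $y_i=\lambda_ih_iy_{i-1}$, and we set $l_i=l(\lambda_i)+l(h_i)$. For $i<i'$, write $y_{i'}=\gamma y_i$, where $\gamma$ has size $L=l_{i+1}+\dots+l_{i'}$. Then
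\[
|\gamma\xi-\xi|\leq e^{CL}|y_i-\xi|+|y_{i'}-\xi|.
\]
Since $h_{i+1}\xi=\xi$, Lemma \ref{generic} applies to $\gamma\xi$ and yields $\min\{D(y_i),D(y_{i'})\}\leq(C_1L)^\tau$ for some $C_1\geq 1$. In terms of $t_i=\max\{1,D(y_i)^{1/\tau}/C_1\}$, this reads
\begin{equation}\label{sep}
\min\{t_i,t_{i'}\}\leq l_{i+1}+\dots+l_{i'} .
\end{equation}

For $t\geq1$, let $n(t)$ be the number of $i$ with $t_i>t$. By \eqref{sep}, the sum of the $l_k$ between two consecutive such indices exceeds $t$. This sum has either a term larger than $\sqrt t$, or more than $\sqrt t$ terms. Consequently,
\[
\max\{n(t)-1,0\}\leq\#\{i\geq2:l_i>\sqrt t\}+J/\sqrt t .
\]
Let $i_*$ maximize $D(y_i)$. Integrating over $[1,\infty)$ with respect to $dt/t$, we find $\sum_{i\neq i_*}\log t_i\leq2\sum_{i\geq2}\log l_i+2J$. Hence
\[
\prod_{i\neq i_*}D(y_i)\leq(C_1e^2)^{\tau J}\prod_{i\geq2}l_i^{2\tau},\qquad\text{where }\ l_i\leq l(\lambda_i)(1+|h_i|).
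\]
For small $\eta$, we have $(C_1e^2N^2m^2)^{8\tau}(1+Nm)^8\leq\eta^{-m/4}$ for all $m\geq1$. By the choice of the costs, the value of the word is then at most $D(y_{i_*})^8/\prod_i(1+l(\gamma_i))^8$, which does not exceed $D^*(x)^8$.
\end{proof}

As $U_H,U_\Lambda\geq1$, the lemma gives the bound on $\|\Omega^{\pm1}\|_4$. We discard an invariant null set outside of which all these functions are finite. Adding a letter at the beginning of a word shows that
\[
U_H(x)\geq U_\Lambda(hx)/\mathsf c(h),\qquad U_\Lambda(x)\geq D(\lambda x)^8U_H(\lambda x)/\mathsf c(\lambda).
\]
Multiply each inequality by the same one for the inverse letter at the image point. For all letters $h$ and $\lambda$, this gives
\begin{equation}\label{pp}
\Theta(x)\Theta(hx)\leq\mathsf c(h)^2,\qquad \Omega(x)\Omega(\lambda x)\leq\mathsf c(\lambda)^2 .
\end{equation}
These two inequalities are our substitute for ping-pong.

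\subsection{Proof of Proposition \ref{weight}: the bound for $Z_m$}
The map $r\mapsto E_r^m$ extends to an entire function of exponential type at most $Cm$, bounded by $\eta^m$ on $\R$. By Bernstein's inequality and \eqref{atom}, the operator $Z=\partial_r^kZ_m$ has norm at most $(C\eta)^m$.

For $i\in\mathbb Z$, let $\one_i$ be the indicator of $\{2^i\leq\Omega<2^{i+1}\}$. For fixed $n$, the sum of the blocks $\Omega\one_iZ\one_j\Omega$ with $i+j=n$ is a direct sum, of norm at most $2^{n+2}\|Z\|$. So the blocks with $2^{i+j}\leq\eta^{-m/2}$ contribute at most $8(C\eta^{1/2})^m$ in total.

In the other blocks, \eqref{pp} gives $\one_i\pi_r(\lambda)\one_j=0$ for every letter $\lambda$ with $|\lambda|\leq m$. The atom at $e$ has been removed from $Z_m$, so only the integral operator \eqref{kernel} remains. The kernel of the sum of these blocks is bounded by
\[
C^m\Omega(x)\Omega(x')\one_{\{\Omega(x)\Omega(x')>\eta^{-m/2}\}}\leq C^m\eta^{m/2}\Omega(x)^2\Omega(x')^2 .
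\]
Its Hilbert--Schmidt norm is at most $C^m\eta^{m/2}\|\Omega\|_4^4$. \qed

\subsection{Proof of Proposition \ref{weight}: the bound for $Y_n$}
Let $\bar A_n'$ be $\bar A_n$ without the term $h=e$. It suffices to bound $\mathcal A=\Omega^{-1}\bar A'_n\Omega^{-1}$, which is symmetric and preserves positivity. Put $\mathcal U_0=\Sp$ and $\mathcal U_m=\{\Theta>(1+2m)^M\}$ for $m\geq1$. By \eqref{pp}, no letter $h$ with $|h|\leq2m$ maps a point of $\mathcal U_m$ into $\mathcal U_m$. The sets $h\,\mathcal U_m$ with $|h|\leq m$ are therefore disjoint, and \eqref{aff1} gives
\begin{equation}\label{off}
\|A_0^m\one_{\mathcal U_m}\|\leq\|\alpha^{*m}\|_{\ell^2}\leq Ce^{-cm^{1/3}} .
\end{equation}

Let $n'=[n/2]$. By \eqref{pp}, we have $\Omega^{-1}(x)\Omega^{-1}(hx)\leq(1+n)^{2M}$ for every $h$ occurring in $\bar A'_n$. Thus, by \eqref{off},
\[
\|\one_{\mathcal U_{n'}}\mathcal A\|=\|\mathcal A\one_{\mathcal U_{n'}}\|\leq C(1+n)^{2M+3}\|A_0^{n'}\one_{\mathcal U_{n'}}\|\leq Cn^{-3/2}.
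\]
The complement of $\mathcal U_{n'}$ is the union of the sets $V_m=\mathcal U_m\setminus\mathcal U_{m+1}$ with $m<n'$, and $\Omega^{-1}\leq(3+2m)^MD^{-8}$ on $V_m$. For $m'\leq m<n'$, we use the domination of $\bar A_n$ by $\bar A_{n-m}\bar A_m$, and then \eqref{aff1}, \eqref{depth} and \eqref{off}:
\begin{align*}
\|\one_{V_{m'}}\mathcal A\one_{V_m}\|&\leq(3+2m)^{2M}\,\|D^{-8}\bar A_{n-m}D^{-8}\|\,\|D^8\bar A_mD^{-8}\one_{\mathcal U_m}\|\\
&\leq Cn^{-3/2}(1+m)^{2M+11}e^{-cm^{1/3}} .
\end{align*}
The blocks with $m'>m$ are the adjoints of these. Summing over $m$ and $m'$ ends the proof. \qed

\section{The resolvent at the edge of the spectrum}\label{s-res}

We now check that the square root singularity of the resolvent of $A_r$ survives the addition of $E_r$.

\subsection{Formulation of the result}
For $b\geq0$, set
\[
T_r^0=A_r+bE_r,\qquad\theta(r)=b\,\widehat\omega(r),\qquad T_r=T_r^0+\theta(r)\Pi=\pi_r(\alpha+b\nu)\geq0 .
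\]
Let $b_0=1/(\widehat\omega(0)Q_0(0))$, a number which does not depend on $\eta$.

\begin{proposition}\label{res}
For small $\eta$ and any $b\in[0,2b_0]$, there is $\varrho=\varrho_b=1+O(\eta)$ such that $T_r^0\leq\varrho$ for all $r$, and the following holds with the notation of Section \ref{s-crit}.
\begin{enumerate}
\item Conditions {\rm(C1)} and {\rm(C2)} hold with $\beta=1/2$ and $\mathcal V=L^\infty(\Sp)$. Moreover, $Q'(\ee,r;f,f')$ converges as $\ee\downarrow0$, for any $r,f,f'$.
\item The function $r\mapsto Q(0,r)-Q_0(r)$ is even and has $C^2(\R)$ norm $O(\eta^{1/2})$.
\item $Q(0,0)$ is differentiable in $b$, with derivative $O(\eta^{1/2})$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{res}}
Let $p(s)=\sum_{n\geq0}\alpha^{*n}(e)s^n$ and $w(s)=sp(s)$. By \eqref{aff1}, these functions are smooth on $[0,1]$. Let $q(u)=\sum_{m\geq0}\nu^{*m}(e)u^m$. By \eqref{atom}, $q=1+O(\eta)$ on any fixed disc. Hence the equation $uq(u)=v$ has a holomorphic solution $u(v)=v(1+O(\eta))$ on the disc $|v|\leq4b_0p(1)$, real for real $v$. The holomorphic function $R(v)=(q(u(v))-1)/v$ is $O(\eta)$ on this disc. For $s\in(0,1]$, we take $u=u(bw(s))$ and define
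\begin{gather*}
z(s)=\frac{p(s)+q(u)-1}{w(s)}=\frac1s+bR(bw(s)),\\
Y=\frac1{p(s)}\sum_{n\geq1}s^nY_n,\qquad Z=\frac1{q(u)}\sum_{m\geq1}u^mZ_m .
\end{gather*}
Since $z'(s)=-s^{-2}+O(\eta)$, the function $z$ decreases from $\infty$ to $\varrho:=z(1)$.

For $s<1$, we have $(1+Y)^{-1}=p(s)(1-sA_r)$ and $(1+Z)^{-1}=q(u)(1-uE_r)$. Adding these equalities gives the subordination identity
\[
w(s)\big(z(s)-T_r^0\big)=(1+Y)^{-1}+(1+Z)^{-1}-1=(1+Y)^{-1}(1-YZ)(1+Z)^{-1}.
\]
For small $s$ we may invert it, and we obtain
\begin{equation}\label{sub}
(z(s)-T_r^0)^{-1}=w(s)\Big[1+Z+\sum_{j\geq0}(1+Z)(YZ)^jY(1+Z)\Big].
\end{equation}

By Proposition \ref{weight}, the series for $\bY=\Omega^{-1}Y\Omega^{-1}$ and $\bZ=\Omega Z\Omega$ converge in norm for all $s\in(0,1]$. Their sums are of class $C^2$ in $r$, and
\begin{equation}\label{small}
\bY=O(1),\qquad\bZ=O(\eta^{1/2}),
\end{equation}
together with their first two derivatives in $r$. For $f\in L^\infty(\Sp)$, the function $\tilde f=\Omega(1+Z)f=\Omega f+\bZ\Omega^{-1}f$ lies in $L^2(\Sp)$, with norm at most $C\|f\|_\infty$. For small $s$ and $f,f'\in L^\infty(\Sp)$, formula \eqref{sub} becomes
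\begin{equation}\label{formula}
\ip{(z(s)-T_r^0)^{-1}f}{f'}=w(s)\Big[\ip f{f'}+\ip{\bZ\Omega^{-1}f}{\Omega^{-1}f'}+\ip{(1-\bY\bZ)^{-1}\bY\tilde f}{\tilde f'}\Big].
\end{equation}
By \eqref{small}, the right-hand side is real analytic in $s\in(0,1)$. Thus the Stieltjes transform of the spectral measure of $f$ continues analytically along the real axis from $\infty$ down to $\varrho$. By the Stieltjes inversion formula, such a transform is singular at the top of the support of the measure. So this support lies in $(-\infty,\varrho]$. As $L^\infty$ is dense in $L^2$, we conclude that $T_r^0\leq\varrho$ and that \eqref{formula} holds for all $s\in(0,1)$. It expresses $Q(\ee,r;f,f')$ for $\ee=z(s)-\varrho$, and $\ee\sim|z'(1)|(1-s)$ as $s\to 1$. We define $Q(0,r;f,f')$ as its right-hand side at $s=1$.

\emph{Assertion} (1). In \eqref{formula}, all the ingredients except $\bY$ are Lipschitz in $s$, and so are their derivatives in $r$. With $\bY_n=\Omega^{-1}Y_n\Omega^{-1}$, we have
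\[
\bY(1)-\bY(s)=\frac1{p(1)}\sum_{n\geq1}(1-s^n)\bY_n+O(1-s).
\]
Since $\sum_n(1-s^n)n^{-3/2}\sim2\sqrt{\pi(1-s)}$, this difference and its derivative in $r$ are $O(\sqrt{1-s})$. This proves (C1), and shows that $Q'$ is Lipschitz in $r$, uniformly in $\ee$.

The sequence $n^{3/2}\bY_n$ is bounded. By Proposition \ref{aff}, its matrix coefficients converge on a dense subspace, so it has a weak limit $\bY_\infty$. Using the identity
\[
(1-\bY(1)\bZ)^{-1}\bY(1)-(1-\bY(s)\bZ)^{-1}\bY(s)=(1-\bY(1)\bZ)^{-1}\big(\bY(1)-\bY(s)\big)(1-\bZ\bY(s))^{-1},
\]
we get, with all the terms on the right evaluated at $s=1$,
\[
\lim_{\ee\downarrow0}Q'(\ee,r;f,f')=2\sqrt{\pi/|z'(1)|}\ \ip{(1-\bY\bZ)^{-1}\bY_\infty(1-\bZ\bY)^{-1}\tilde f}{\tilde f'} .
\]
For $r=0$ and $f=f'=1$, this equals $2\sqrt\pi\lim_n n^{3/2}\ip{A_0^n1}{1}+O(\eta^{1/2})$ by \eqref{small}. It is positive for small $\eta$, by Proposition \ref{aff}. Together with the Lipschitz bound in $r$, this proves (C2).

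\emph{Assertions} (2) \emph{and} (3). Take $s=1$ and $f=f'=1$ in \eqref{formula}. If $\bZ$ is replaced by $0$, the result is $p(1)+\sum_{n\geq 1}\ip{Y_n1}{1}=Q_0(r)$. So the bound in (2) follows from \eqref{small}. The function $Q(0,r)$ is even because it is real and $T^0_{-r}$ is the complex conjugate of $T_r^0$. Finally, the right-hand side of \eqref{formula} depends on $b$ only through $\bZ$. This operator is a holomorphic function of $v=bw(1)$, of norm $O(\eta^{1/2})$ on the whole disc $|v|\leq4b_0p(1)$. Cauchy's estimate gives (3). \qed

\section{Proofs of the main results}\label{s-proof}

\subsection{The critical parameter}
Write $b=t/(1-t)$, so that $\mu_t$ is a multiple of $\alpha+b\nu$. Multiplying a measure by a constant does not change $\varrho(\mu)^{-n}\mu^{*n}$, and we work with $\mu=\alpha+b\nu$.

Let us check that $\mu$ is non-degenerate for $b>0$. If $d\geq3$, the closed group generated by its support strictly contains the maximal subgroup $K$. If $d=2$, this group contains a one-parameter group of translations, which lies in the closure of $H$. Proper closed subgroups of $\mathrm{PSL}_2(\R)$ of positive dimension are solvable, whereas $\Lambda$ is non-amenable by \eqref{atom} and Kesten's criterion. In both cases the group is $G$.

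For small $\eta$ and $b\leq2b_0$, \eqref{Q0} and Proposition \ref{res}(2) give $Q(0,0)-Q(0,r)\geq c\min\{1,r^2\}$. Put $\Phi(b)=b\,\widehat\omega(0)Q(0,0)$. Since $0\leq\widehat\omega(r)\leq\widehat\omega(0)$ and $Q(0,r)\geq0$,
\begin{equation}\label{B}
B(r)=1-\theta(r)Q(0,r)\geq1-\Phi(b)+cb\min\{1,r^2\}.
\end{equation}
By Proposition \ref{res}, $\Phi'(b)=1/b_0+O(\eta^{1/2})$ on $[0,2b_0]$, and $\Phi(0)=0$. Hence $\Phi$ is increasing and takes the value $1$ at a unique point $b_c\in(0,2b_0)$. We set $t_c=b_c/(1+b_c)$.

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}
Take $b=b_c$. The function $B$ is even, of class $C^2$ and vanishes at $0$, so that (C3) follows from \eqref{B}. Thus Proposition \ref{crit} applies with $\beta=1/2$. For $F\in C_c^\infty(X)$, the families $f_r=(1+r^2)^d\widehat F(r)$ and $f'_r=(1+r^2)^{-d}$ are admissible. By \eqref{inv} and \eqref{crit3},
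\begin{equation}\label{final}
\lim_{n\to\infty}n^{5/4}\varrho^{-n}\int_GF(go)\,\mu^{*n}(dg)=c_2\,Q(0,0)\,Q(0,0;\widehat F(0),1).
\end{equation}
By \eqref{krein}, we have
\[
Q(\ee,0;f,1)=\big(1-\theta(0)Q(\ee,0)\big)\ip{(\varrho+\ee-T_0)^{-1}f}{1},
\]
which is non-negative for $f\geq0$, because $T_0$ preserves positivity. On continuous functions, $f\mapsto c_2Q(0,0)Q(0,0;f,1)$ is therefore integration against a positive measure $\varpi$, of mass $c_2Q(0,0)^2>0$. The limit \eqref{final} equals $\int_XF\psi$, where
\[
\psi(go)=\int_{\Sp}e^{-\frac{d-1}2\sigma(g^{-1},x)}\,\varpi(dx)
\]
is smooth and positive. We have $\varrho(\mu)=\|T_0\|\leq\varrho$, and equality holds because the limit is not zero. Replacing $n$ by $n+1$ in \eqref{final} shows that $\mu*\psi=\varrho\psi$. By positivity, the convergence extends to continuous compactly supported $F$. This proves Theorem \ref{main}.

The upper bound in Corollary \ref{cor} follows at once. For the lower bound, cover the preimage in $G$ of a closed ball of $X$ by finitely many sets $\gamma^{-1}U$, with $\gamma$ in the group generated by the support of $\mu$. Since $\mu(e)>0$, all these $\gamma$ are atoms of a single power $\mu^{*k}$. It remains to use $\mu^{*(n+k)}(U)\geq\mu^{*k}(\gamma)\mu^{*n}(\gamma^{-1}U)$. \qed

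\subsection{Proof of Theorem \ref{phase}}
Assume first that $0<b<b_c$. By \eqref{B}, the denominator in \eqref{krein} is at least $1-\Phi(b)>0$, and $T_r\leq\varrho$. By Proposition \ref{res}(1) and dominated convergence, $\ee^{-1/2}(I_{\mathbf f}(0)-I_{\mathbf f}(\ee))$ has a finite limit for any admissible $\mathbf f$. Lemma \ref{taub}, polarization and \eqref{inv} show that $n^{3/2}\varrho^{-n}\int F(go)\mu^{*n}(dg)$ converges for any $F\in C_c^\infty(X)$.

To see that the limit measure is not zero, take $F=\chi*\chi$, where $\chi\geq0$ is a non-zero, smooth, compactly supported and $K$-bi-invariant function. Then \eqref{inv} involves the family $f_r=\widehat\chi(r)$, and \eqref{krein} gives
\[
\ee^{-1/2}\big(I_{\mathbf f}(0)-I_{\mathbf f}(\ee)\big)\geq\int_0^\infty\widehat\chi(r)^2Q'(\ee,r;1,1)\,\fm(r)dr .
\]
By (C2), this stays away from $0$. Hence $\varrho=\varrho(\mu)$ and the exponent is $3/2$.

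For $b>b_c$, by Kogler's theorem it suffices to show that $T_0$ is quasicompact. Note that $T_0\geq0$ has the same essential spectrum as $T_0^0$. If $b\leq2b_0$, the function $\ee\mapsto\theta(0)Q(\ee,0)$ decreases continuously from $\Phi(b)>1$ to $0$. So $T_0$ has an eigenvalue larger than $\varrho$, while $T_0^0\leq\varrho$.

If $b\geq2b_0$, consider the convex function $\mathcal N(b)=\|A_0+b\,\widehat\omega(0)\Pi\|$, which does not depend on $\eta$. We have $\mathcal N(0)\leq1$, and $\mathcal N(2b_0)>1$ because $2b_0\widehat\omega(0)Q_0(0)=2>1$. Hence $\mathcal N(b)\geq1+cb$ for $b\geq2b_0$. If $2\eta<c$, then $\|T_0\|\geq1+cb-b\eta>1+b\eta\geq\|T_0^0\|$, and $T_0$ is again quasicompact. \qed

\subsection{Proof of Theorem \ref{tower}}
We write $G_d$, $K_d$, $X_d$ to indicate the dimension. We construct by induction finite, symmetric, compactly supported and non-degenerate measures $\mu^{(d)}$ on $G_d$, such that Proposition \ref{crit} applies to $T_r=\pi_r(\mu^{(d)})$, with $\beta=2^{1-d}$ and with $\mathcal V$ the space of constants. By \eqref{inv} and \eqref{crit3}, the quantity $n^{1+2^{-d}}\varrho^{-n}\int F(go)(\mu^{(d)})^{*n}(dg)$ then tends to $c\int_XF\varphi_0$, with $c>0$, for any radial $F\in C_c^\infty(X_d)$. The theorem follows by normalizing $\mu^{(d)}$ and approximating the indicator of a ball.

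We start with $\mu^{(2)}=\alpha+b_c\nu$. Given $\mu^{(d)}$, view $G_d$ as the subgroup of $G_{d+1}$ fixing the first basis vector, and let $\pi_r$ now be the representations of $G_{d+1}$. Put $T_r^0=\pi_r(\mu^{(d)})$. The group $G_d$ acts on each hemisphere $\{\pm x_1>0\}$ as it does on $X_d$, with $|x_1|=1/\cosh\ell$, where $\ell$ is the distance to $o$. Multiplication by $|x_1|^{d/2+ir}$ identifies the restriction of $\pi_r$ to $G_d$ with two copies of $L^2(X_d)$. In each copy the constant function becomes a fixed multiple of
\[
F_r=(\cosh\ell)^{-d/2-ir}.
\]
By the Plancherel formula on $X_d$, we have $0\leq T_r^0\leq\varrho$. Moreover, $Q(\ee,r)$ is a fixed multiple of the integral $I_{\mathbf f}(\ee)$ attached to $\mu^{(d)}$, where $\mathbf f$ is the spherical transform of $F_r$.

For the spherical transform $\mathbf f$ of a radial function $F$ on $X_d$, we have $\|\mathbf f\|_*\leq\|F\|_2+\int|F|\varphi_0$. The volume element is $O(e^{(d-1)\ell})d\ell$ and $\varphi_0=O((1+\ell)e^{-(d-1)\ell/2})$, so this bound is finite for $F=(1+\ell)^2F_0$. In particular, the transform of $F_r$ is bounded and Lipschitz in $r$ for the norm $\|\cdot\|_*$. As $\int F_0\varphi_0>0$, conditions (C1) and (C2) with $\beta=2^{-d}$ follow from \eqref{crit1} and \eqref{crit2} for $\mu^{(d)}$.

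Next, $Q(0,r)=\widehat\chi(r)$ for the measure $\chi=\sum_n\varrho^{-n-1}(\mu^{(d)})^{*n}$ on $G_{d+1}$. For $g\in G_d$, we have $|\sigma(g,x)|\leq\ell(x)+\ell(gx)$. The moment condition of Lemma \ref{shape} thus follows from \eqref{crit1} applied to $(1+\ell)^2F_0$. That lemma gives (C3) for the constant function $\theta=1/Q(0,0)$. We complete the induction by taking for $\mu^{(d+1)}$ the sum of $\mu^{(d)}$ and of $\theta$ times the Haar probability measure of $K_{d+1}$. It is non-degenerate because $K_{d+1}$ is a maximal subgroup. \qed

\appendix

\section{General position and approximation}\label{app}

\subsection{Proof of Lemma \ref{generic}}
We use a Borel--Cantelli argument, as in the work of Kaloshin and Rodnianski \cite{KR}. Fix the $\lambda_i$, and write $h_i=g_0h_i^0g_0^{-1}$, where the $h_i^0\in G(\Q)\setminus\{e\}$ are fixed. We regard $\gamma=\lambda_jh_j\cdots h_2\lambda_1$ and $\xi=g_0\xi_0$ as functions of $g_0$.

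We first claim that $\gamma\xi\neq\xi$ for some $g_0$. Choose distinct points $x_+,x_-\in\Sp$ such that no $\lambda_i$ fixes $x_+$, no $h_i^0$ fixes $x_-$, and $x_-\neq\xi_0$. Let $g_0$ run through the powers of a hyperbolic element with attracting point $x_+$ and repelling point $x_-$. Then $\xi\to x_+$, and each $h_i$ tends to the constant $x_+$, locally uniformly on $\Sp\setminus\{x_+\}$. By induction on $j$, we get $\gamma\xi\to\lambda_jx_+\neq x_+$, which proves the claim.

The Lie algebra of $G$ is spanned by rational nilpotent matrices $N_1,\dots,N_k$. Take $g_0=e^{\zeta_1N_1}\cdots e^{\zeta_kN_k}$. This is a polynomial map of $\zeta\in\R^k$, with rational coefficients, whose image contains a neighbourhood of $e$. Let $v=g_0(\xi_0,1)$. By the claim and by analyticity, some coordinate of $\gamma v\wedge v$ is a non-zero polynomial in $\zeta$. Put $L=\sum|h_i|+\sum\hgt(\lambda_i)$. After multiplication by a positive integer at most $e^{CL}$, this polynomial has integer coefficients bounded by $e^{CL}$, and its degree is at most $CL$.

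There are at most $\exp(Cn^{k+1})$ non-zero integer polynomials $P$ in $k$ variables with degree at most $n$ and coefficients bounded by $e^n$. Each of them satisfies $\sup_{[0,1]^k}|P|\geq e^{-Cn}$. The Remez inequality of \cite{BrG} states that
\[
\mathrm{Leb}\big\{\zeta\in[0,1]^k:|P(\zeta)|\leq\delta\textstyle\sup_{[0,1]^k}|P|\big\}\leq4k\,\delta^{1/n}.
\]
Take $\delta=\exp(-n^{k+3})$ and apply the Borel--Cantelli lemma. For almost every $\zeta\in[0,1]^k$, there is a constant $C$ such that $|P(\zeta)|\geq\exp(-Cn^{k+3})$ for all $n$ and all such $P$. Fix such a $\zeta$. Since $\|\gamma v\|\leq e^{CL}$, we obtain $|\gamma\xi-\xi|\geq\exp(-CL^{k+3})$. This is the lemma, with $\tau=k+3$. \qed

\subsection{Proof of Lemma \ref{approx} for $d\geq3$}
As in \cite{BQ}, we use a spectral gap in $K$. By Lubotzky, Phillips and Sarnak \cite{LPS}, there is a finite symmetric subset of $\mathrm{SO}(3,\Q)$ whose averaging operator has norm at most $\sqrt5/3$ in every non-trivial irreducible representation of $\mathrm{SO}(3)$. Let $\Sigma$ be the union of its copies in the coordinate subgroups $\mathrm{SO}(3)\subset K$. Every element of $K$ is a product of a bounded number of elements of these subgroups. So a vector which is almost invariant under $\Sigma$ is almost invariant under $K$, and hence close to a $K$-invariant vector.

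Let $\nu_1$ be the average of $\delta_e$ and of the uniform measure on $\Sigma$. The operator $\pi_r(\nu_1)$ is non-negative, does not depend on $r$, and satisfies $\|\pi_r(\nu_1)-\Pi\|<1$. We take for $\omega$ the Haar probability measure of $K$, and $\nu=\nu_1^{*n}$ with $n=O(\log(1/\eta))$. \qed

\subsection{Proof of Lemma \ref{approx} for $d=2$}
Here $K$ is abelian, and we use Hecke operators instead. Identify $G$ with $\mathrm{PSL}_2(\R)$ through the action on symmetric matrices. Let $\Gamma_1=\mathrm{PSL}_2(\mathbb Z)$, and normalize the Haar measure so that $\Gamma_1\backslash G$ has volume $1$. For a prime $p$, let $M_p\subset G$ be the image of the set of integer matrices of determinant $p$. It is symmetric and consists of $p+1$ cosets of $\Gamma_1$. As elements of $\mathrm{SO}_0(2,1)$, its matrices have entries in $(2p)^{-1}\mathbb Z$. The Hecke operator
\[
\mathcal T_pF(x)=\frac1{p+1}\sum_{\gamma\in\Gamma_1\backslash M_p}F(\gamma x)
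\]
has norm $O(p^{-1/4})$ on the functions of mean zero in $L^2(\Gamma_1\backslash G)$, by the theorem of Gelbart and Jacquet \cite{GJ}; see \cite{COU}. The same bound holds for functions with values in a Hilbert space.

Fix a continuous, compactly supported and $K$-bi-invariant probability density $\chi$. It is symmetric. Put $\omega_0=\chi*\chi$ and
\[
\nu_0=\frac1{p+1}\sum_{\gamma\in M_p}\omega_0(\gamma)\,\delta_\gamma .
\]
Let $\pi$ be a unitary representation of $G$. To a vector $f$, attach the function $F(x)=\sum_{\gamma\in\Gamma_1}\chi(\gamma x)\pi(\gamma x)^{-1}f$ on $\Gamma_1\backslash G$. Its norm is at most $C\|f\|$ and its mean is $\pi(\chi)f$. Attach $F'$ to $f'$ in the same way. Unfolding gives
\[
\ip{\mathcal T_pF}{F'}=\frac1{p+1}\sum_{\gamma\in M_p}\ip{\pi(\gamma)f}{f'}\int_G\chi(\gamma^{-1}x)\chi(x)\,dx=\ip{\pi(\nu_0)f}{f'} .
\]
The scalar product of the two means is $\ip{\pi(\omega_0)f}{f'}$. Hence $\|\pi(\nu_0)-\pi(\omega_0)\|\leq Cp^{-1/4}$, uniformly in $\pi$. The trivial representation shows that $\nu_0$ has mass $1+O(p^{-1/4})$. We take $\omega=\omega_0*\omega_0$, and for $\nu$ the normalization of $\nu_0*\nu_0$, with a sufficiently large prime $p=O(\eta^{-4})$. \qed

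\begin{thebibliography}{99}

\bibitem{BQ} Y. Benoist and J.-F. Quint, On the regularity of stationary measures, \emph{Israel J. Math.} 226 (2018).

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular variation}, Cambridge University Press, 1987.

\bibitem{Bou} P. Bougerol, Th\'eor\`eme central limite local sur certains groupes de Lie, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981).

\bibitem{Bg} J. Bourgain, Finitely supported measures on $SL_2(\R)$ which are absolutely continuous at infinity, in \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 2050, Springer, 2012.

\bibitem{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, Local spectral gap in simple Lie groups and applications, \emph{Invent. Math.} 208 (2017).

\bibitem{Bre} E. Breuillard, \emph{Random walks on Lie groups}, lecture notes.

\bibitem{BrG} Yu. A. Brudnyi and M. I. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973).

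\bibitem{Car} D. I. Cartwright, Some examples of random walks on free products of discrete groups, \emph{Ann. Mat. Pura Appl.} 151 (1988).

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, Hecke operators and equidistribution of Hecke points, \emph{Invent. Math.} 144 (2001).

\bibitem{DPT} M. Dussaule, M. Peign\'e and S. Tapie, Exotic local limit theorems at the phase transition in free products, arXiv:2303.05818.

\bibitem{FS} F. Faure and J. Sj\"ostrand, Upper bound on the density of Ruelle resonances for Anosov flows, \emph{Comm. Math. Phys.} 308 (2011).

\bibitem{GJ} S. Gelbart and H. Jacquet, A relation between automorphic representations of $GL(2)$ and $GL(3)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978).

\bibitem{Gou} S. Gou\"ezel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem{GQX} I. Grama, J.-F. Quint and H. Xiao, Conditioned random walks on linear groups II: local limit theorems, arXiv preprint, 2024.

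\bibitem{Hel} S. Helgason, \emph{Geometric analysis on symmetric spaces}, American Mathematical Society, 1994.

\bibitem{KR} V. Kaloshin and I. Rodnianski, Diophantine properties of elements of $SO(3)$, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{Kog} C. Kogler, Local limit theorem for random walks on symmetric spaces, arXiv:2211.11128.

\bibitem{Lal} S. P. Lalley, Finite range random walk on free groups and homogeneous trees, \emph{Ann. Probab.} 21 (1993).

\bibitem{LPP} \'E. Le Page and M. Peign\'e, A local limit theorem on the semi-direct product of $\R^{*+}$ and $\R^d$, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Hecke operators and distributing points on the sphere I, II, \emph{Comm. Pure Appl. Math.} 39 (1986) and 40 (1987).

\bibitem{Sax} N. de Saxc\'e, \emph{Th\'eor\`eme central limite local sur $SL_2(\R)$}, \'Ecole Normale Sup\'erieure, 2008.

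\bibitem{Sie} C. L. Siegel, Iteration of analytic functions, \emph{Ann. of Math.} 43 (1942).

\bibitem{Tan} P. Tang, Return probabilities on nonunimodular transitive graphs, arXiv:2106.03174.

\bibitem{Woe} W. Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
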